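\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{co}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\O{\mathcal O}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\HH{\mathcal H}
\def\m{\mathfrak m}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\He}{He}

\begin{document}

\title[Lifts of $p^n$-torsion local systems]{Lifts of $p^n$-torsion local systems to families with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 14F30, 14F20, 11S15}

\begin{abstract}
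Let $p$ be a prime and $R$ a ring without $p$-torsion which is henselian along $p$. We prove that every $p^n$-torsion \'etale local system on $\spec R[1/p]$ is a quotient of two lattices in the $p$-adic cohomology of a smooth projective $R$-scheme. In particular, on an affinoid with good reduction, every torsion local system is a quotient of crystalline lattices. Over a complete discrete valuation ring with arbitrary residue field, we bound the dimension of the scheme in terms of ramification. Over a number field, every $p^n$-torsion representation unramified outside $p$ occurs in a variety with good reduction everywhere, after a base change which is unramified at $p$ and preserves the image of the representation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\renewcommand\thetheorem{\thesection.\arabic{theorem}}

Let $p$ be a prime number; $p=2$ is allowed. We call a ring $R$ \emph{$p$-henselian} if it has no $p$-torsion and $(R,pR)$ is a henselian pair. Every $p$-adically complete ring without $p$-torsion is of this kind. Put $S=\spec R[1/p]$. By a \emph{torsion local system} on $S$ we mean a locally constant \'etale sheaf of finite abelian $p$-groups.

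Let $X$ be a finite disjoint union of smooth projective schemes $\pi_j:X_j\to\spec R$ of relative dimensions $r_j$. Its middle cohomology is the lisse sheaf
$$\HH(X)=\bigoplus_j R^{r_j}\pi_{j*}\Z_p$$
on $S$. We say that $X$ \emph{realizes} a torsion local system $T$ if $\HH(X)$ is torsion free and $T\simeq\Lambda/\Lambda'$ for some lisse subsheaves $\Lambda'\subset\Lambda$ of finite index in $\HH(X)$. Our main result is the following.

\begin{theorem}\label{intro:main}
Let $R$ be a $p$-henselian ring. Every torsion local system on $\spec R[1/p]$ is realized by a smooth projective $R$-scheme $X$. Given $a\geq1$, one can choose $X$ so that its reduction modulo $p^a$ is the base change of a smooth projective $\Z/p^a\Z$-scheme.
\end{theorem}

The ring $R$ need not be regular, or even noetherian. When it is smooth, the sheaves $R^i\pi_*\Q_p$ are crystalline by the relative comparison theorem (see \cite{GR}), and we get:

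\begin{co}\label{intro:cris}
Let $\O_K$ be a complete discrete valuation ring of mixed characteristic with perfect residue field, and $R$ the $p$-adic completion of a smooth $\O_K$-algebra. Every torsion local system on $\spec R[1/p]$ is a quotient of two lattices in a crystalline $\Q_p$-local system.
\end{co}

Over a field we can also control the dimension. Let $K$ be a complete discrete valuation field of mixed characteristic $(0,p)$, with \emph{arbitrary} residue field and absolute ramification index $e$. Denote by $G_K^{(\mu)}$ the non logarithmic filtration of Abbes and Saito \cite{AS}. For a perfect residue field, this is the upper filtration in the numbering of \cite{Fo}.

\begin{theorem}\label{intro:bound}
Let $T$ be a finite dimensional $\F_p$-representation of $G_K$ with splitting field $L$. Assume that $\O_L$ is generated by $d\geq1$ elements as an $\O_K$-algebra, and that $G_K^{(es)}$ acts trivially on $T$ for some integer $s\geq1$. Then $T$ is realized by a smooth projective $\O_K$-scheme of relative dimension $d(p^s-1)$.
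\end{theorem}

\begin{remark}
Exponential growth in $s$ cannot be avoided. Suppose that $p$ is odd and the residue field is perfect, so that one may take $d=1$. If $\mu$ is the last break of $T$, the theorem gives a dimension less than $p^{\mu/e+1}$. On the other hand, the ramification bound of \cite{CL} shows that if $T$ is a quotient of semi-stable lattices with Hodge--Tate weights in $\{0,\dots,r\}$, $r\geq1$, then $r>p^{(\mu-1)/e-3}$.
\end{remark}

Finally, there is a global statement. A representation realized by a smooth projective scheme over a ring of integers is unramified outside $p$. Up to a mild base change, there is no other restriction.

\begin{theorem}\label{intro:global}
Let $F$ be a number field and $T$ a finite $\Z_p[G_F]$-module, unramified at all finite places not dividing $p$. Fix a finite set $\Sigma$ of finite places of $F$ and a finite Galois extension $E/F$. There exist a finite extension $F'/F$, unramified above $\Sigma$ and linearly disjoint from $E$, and a smooth projective $\O_{F'}$-scheme which realizes $T|_{G_{F'}}$.
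\end{theorem}

Let us compare these results with earlier work. Once the Hodge--Tate weights or the cohomological degree are fixed, good or semi-stable reduction restricts the ramification of torsion representations. This is due to Fontaine \cite{Fo,Fo2}, Abrashkin \cite{Ab}, Hattori \cite{Ha}, Caruso and Liu \cite{CL} and \v Coupek \cite{Co}. In \S5 of \cite{CL}, Caruso and Liu asked whether any restriction remains when the weights are left free. They reduced the problem to representations killed by $p$, and solved it for the tame ones. For finite extensions of $\Q_p$, the question was settled by the theorem of Emerton and Gee \cite{EG} on crystalline lifts. Their proof uses the moduli stack of Galois representations and local duality, and it does not produce varieties. Over a general base, the closest result we know in the literature is Raynaud's theorem that a finite locally free commutative group scheme embeds Zariski locally in an abelian scheme (\cite{BBM}, Th\'eor\`eme 3.1.1). It only reaches local systems which satisfy Fontaine's bound for group schemes. The purpose of this article is to treat all torsion local systems, over general bases and imperfect residue fields.

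We should say what is not proved. Unlike those of \cite{EG}, our lifts have much larger rank than $T$. Moreover, we cannot take $F'=F$ in Theorem \ref{intro:global}, so the corresponding problem over $\Z$ is left open.

\medskip

Here is the idea of the proof. Let $P=(\Z/p\Z)^s$ act on a smooth projective $R$-scheme $X$. The fixed scheme may have very bad reduction, yet by Smith theory its generic fibre is visible in the cohomology of $X$ modulo $p$. In \S2 we make this precise for the universal family of $P$-invariant complete intersections in $(\mathbb P^d)^P$. Invariant complete intersections go back to Godeaux and Serre \cite{Se}, who chose them to avoid the fixed points; here we keep a finite set of fixed points. In \S3 we show that this set can be given by equations
$$f_i(y_1^Q,\dots,y_d^Q)+p^sy_i=0\qquad(1\leq i\leq d)$$
where the $f_i$ are almost arbitrary. If the $f_i$ define a finite \'etale cover $Y$ and $s$ is large, then a part of this set maps onto $Y$. This is an approximation argument in the spirit of Krasner's lemma and of Fontaine's property $(P_m)$. Theorems \ref{intro:main} and \ref{intro:bound} are proved in \S4, and Theorem \ref{intro:global} in \S5.

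\subsubsection*{Conventions}
If $\nu:Y\to S$ is finite \'etale, we write $\F_p^Y$ for $\nu_*\F_p$. The \emph{heart} $\He(Y)$ is the sheaf of functions with sum zero, modulo its intersection with the constant functions. For a set with at least $5$ elements, the heart is a simple and non trivial module over the symmetric group. Sections $\Phi_1,\dots,\Phi_d$ of a line bundle on a smooth variety are \emph{transverse} at a common zero if their differentials are linearly independent there.

\section{Complete intersections with a $p$-group of symmetries}
\renewcommand\thetheorem{\thesubsection.\arabic{theorem}}

In this section, we construct a family $\X\to\U$ of smooth projective varieties over an open subset of an affine space over $\Z$. We then find the heart of its fixed scheme inside its middle cohomology.

\subsection{Definitions and basic properties}\label{subsec:def}

Fix positive integers $d$, $s$, $D_0$ and put
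$$P=(\Z/p\Z)^s,\quad q=p^s,\quad m=2q^2,\quad Q=qm,\quad D=mD_0,\quad r=d(q-1).$$
Let $V_j$ be the $\Z$-module of forms of degree $j$ in $u_0,\dots,u_d$. Let $A=(\mathbb P^d_\Z)^P$, on which $P$ acts by permuting the factors. The fixed scheme is the diagonal $\Delta\simeq\mathbb P^d_\Z$. Denote by $\O_A(j)$ the line bundle of multidegree $(j,\dots,j)$. Its module of sections is $V_j^{\otimes P}$, and restriction to $\Delta$ is the multiplication map
$$\delta:V_j^{\otimes P}\to V_{qj}.$$
Since $\delta$ is surjective, its kernel commutes with base change. Set
$$W=(V_D^{\otimes P})^P\quad\text{and}\quad W_0=W\cap\ker\delta .$$
By averaging, $\delta:W[1/p]\to V_{qD}[1/p]$ is surjective.

In the affine space over $\Z$ attached to $W^d$, let $\U$ be the set of tuples $\Phi=(\Phi_1,\dots,\Phi_d)$ which are transverse at all their common zeros. It is open because $A$ is proper. The zero scheme $\pi:\X\to\U$ is smooth and projective of relative dimension $r$, and $P$ acts on it. Let $\Y=\X\cap\Delta$ be the fixed scheme. We write $\X_\Phi$ and $\Y_\Phi$ for the pull-backs along a point $\Phi$ of $\U$.

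\begin{lemma}\label{lem:fixed}
\begin{enumerate}
\item In characteristic different from $p$, a tuple $\Phi$ is transverse at a zero lying on $\Delta$ if and only if $\delta\Phi$ is. Hence $\Y$ is finite \'etale of degree $(QD_0)^d$ over $\U[1/p]$.
\item The monodromy group of $\Y$ over $\U_{\bar\Q}$ is the full symmetric group.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near a point of $\Delta$, trivialize $\O_A(D)$ by an invariant section $(u_j^D)^{\otimes P}$. The differential of an invariant function at this point has the form $(\xi,\dots,\xi)$, and its restriction to $\Delta$ is $q\xi$. The degree is given by B\'ezout's theorem, since $qD=QD_0$.

(2) The scheme $\U_{\bar\Q}$ is not empty, by Corollary \ref{co:nonempty} below (which only uses (1)). Since $\delta$ is linear and surjective over $\bar\Q$, the group in question is the monodromy group of the intersection of $d$ general hypersurfaces of degree $qD$ in $\mathbb P^d$. It is symmetric by the uniform position lemma (\cite{ACGH}, Chap. III, \S1), applied to the curve cut out by the first $d-1$ of them.
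\end{proof}

\subsection{An equivariant Bertini lemma}

The next statement says that singularities outside $\Delta$ can be removed without changing the fixed scheme. It holds in every characteristic.

\begin{prop}\label{prop:bertini}
Let $k$ be an algebraically closed field and $\Phi\in W^d\otimes k$. Assume that $\Phi$ is transverse at all its zeros on $\Delta$. Then $\Phi+\Psi\in\U(k)$ for all $\Psi$ in a dense open subset of $W_0^d\otimes k$.
\end{prop}

\begin{proof}
Transversality along $\Delta$ is an open condition on $\Psi$, and it holds for $\Psi=0$. So we only need to consider points $z\in A(k)$ outside $\Delta$. Let $P'$ be the stabilizer of $z$, let $\m$ be its maximal ideal, and put $c=d\,[P:P']$. This is the dimension of the fixed locus of $P'$ in $A$.

The diagonal is cut out by sections of $\O_A(1)$, so some section of $\O_A(1)$ vanishes on $\Delta$ and at no point of the orbit $Pz$. Since $\O_A(1)$ is very ample, $\O_A(2q-1)$ separates $1$-jets at any $q$ points. Therefore, for $j\geq2q$, the sections of $\O_A(j)$ vanishing on $\Delta$ have arbitrary $1$-jets at the points of $Pz$. We use this twice.

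First take $j=D/q\geq 2q$ and a section $v$ which vanishes on $\Delta$ but nowhere on $Pz$. Its norm $\prod_{g\in P}g^*v$ does not vanish at $z$. The norm lies in $W_0\otimes k$, as one sees by lifting $v$ to a section vanishing on $\Delta$ over a flat $\Z$-algebra which surjects onto $k$.

Next take $j=D$. Let $v$ vanish on $\Delta$, have a given $1$-jet $\xi\in\m/\m^2$ at $z$, and have zero $1$-jet at the other points of $Pz$. Its trace $\sum_{g\in P}g^*v$ lies in $W_0\otimes k$. As $P'$ acts trivially on the fibre of $\O_A(D)$ at $z$, the $1$-jet of the trace at $z$ is $\sum_{g\in P'}g^*\xi$. Now $P'$ permutes the factors of $A$ freely, so $\m/\m^2$ is a free $k[P']$-module of rank $c$. These jets therefore fill a subspace $M\subset\m/\m^2$ of dimension $c\geq d$.

By the first construction, the $\Psi$ such that $\Phi+\Psi$ vanishes at $z$ form an affine subspace of codimension $d$. Choose a projection of $\m/\m^2$ onto $M$. By the second construction, the projected differentials of $\Phi+\Psi$ define an affine surjection from this subspace onto $M^d$. Linearly dependent tuples have codimension $c-d+1$ in $M^d$. So the $\Psi$ for which $z$ is a non transverse zero have codimension at least $c+1$.

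The points with stabilizer $P'$ form a variety of dimension at most $c$, and $P$ has finitely many subgroups. The proposition follows.
\end{proof}

\begin{co}\label{co:nonempty}
The fibres of $\U$ over $\spec\Z[1/p]$ are not empty.
\end{co}

\begin{proof}
In characteristic different from $p$, the map $\delta$ is onto, so we can choose $\Phi$ with $\delta\Phi$ transverse. Apply Lemma \ref{lem:fixed}.(1) and Proposition \ref{prop:bertini}.
\end{proof}

\subsection{Fixed points and middle cohomology}

We recall the localization theorem of Borel and Quillen (\cite{Qu}, \S4). Let $\eta\in H^*(P,\F_p)$ be the product of the Bocksteins of the non zero elements of $H^1(P,\F_p)$. It is not nilpotent. If $P$ acts on a compact manifold $X$, then the restriction map
$$H^*_P(X,\F_p)\to H^*_P(X^P,\F_p)$$
becomes bijective after inverting $\eta$.

\begin{prop}\label{prop:smith}
On $\U_\Q$, the sheaves $R^b\pi_*\Z_p$ are torsion free, and $\He(\Y)$ is a subquotient of $R^r\pi_*\F_p=(R^r\pi_*\Z_p)/p$.
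\end{prop}

\begin{proof}
Let $X$ be the geometric generic fibre of $\pi$ and $\mathcal G$ the absolute Galois group of the function field of $\U_\Q$. It suffices to prove the statements for the corresponding $\mathcal G$-modules. By the comparison theorem, we may use topological results for $X$.

By the Lefschetz theorem, $X\subset A$ induces isomorphisms on integral homology and cohomology in degrees $b<r$. Poincar\'e duality and the universal coefficient formula then show that the cohomology of $X$ has no torsion. They also show that the geometric monodromy is trivial on $H^b(X,\F_p)$ for $b\neq r$.

The actions of $\mathcal G$ and $P$ commute. Hence $\mathcal G$ acts on $H^*_P(X,\F_p)$, the \'etale cohomology of the stack $[X/P]$. The restriction map to
$$H_P^*(X^P,\F_p)=\F_p^{X^P}\otimes H^*(P,\F_p)$$
is $\mathcal G$-equivariant, with trivial action on $H^*(P,\F_p)$. By localization, its image contains $\F_p^{X^P}\otimes\eta^j$ for large $j$. So $\He(X^P)$ is a subquotient of some $H^i_P(X,\F_p)$.

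Consider the spectral sequence of $\mathcal G$-modules
$$H^{i-b}(P,H^b(X,\F_p))\Longrightarrow H^i_P(X,\F_p).$$
Computing with cochains, each term on the left is a subquotient of a finite sum of copies of $H^b(X,\F_p)$. By Lemma \ref{lem:fixed}.(2), the $\mathcal G$-module $\He(X^P)$ is simple. It is therefore a subquotient of one of the $H^b(X,\F_p)$. The geometric monodromy acts non trivially on it, so $b=r$.
\end{proof}

\begin{remark}
It matters that we argue on the universal family. On a given fibre, the spectral sequence only determines Jordan--H\"older factors, and these do not see wild inertia. On $\U_\Q$ the heart is simple, and being a subquotient is a property which survives any pull-back.
\end{remark}

\begin{co}\label{co:criterion}
Let $S$ be a $\Q$-scheme, $\Phi\in\U(S)$, and $Y\to S$ a finite \'etale morphism of degree everywhere less than $D_0^d$. Assume that there exist an open and closed subscheme $Y^\circ\subset\Y_\Phi$ and an $S$-morphism $\phi:Y^\circ\to Y$ of constant degree $Q^d$. Then $\F_p^Y$ is a subquotient of $\Phi^*R^r\pi_*\F_p$.
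\end{co}

\begin{proof}
Pull-back by $\phi$ followed by extension by zero embeds $\F_p^Y$ in $\F_p^{\Y_\Phi}$. The functions obtained have sum zero, because $p$ divides $Q$. No non zero one is constant, because $Y^\circ$ has smaller degree than $\Y_\Phi$. Hence $\F_p^Y$ embeds in $\He(\Y_\Phi)$.
\end{proof}

\section{Prescribing the fixed points}

In this section, we attach a tuple $\Phi_f$ to a system of equations $f$, and we compare its fixed scheme with the zero scheme of $f$.

\subsection{The sections $\Phi_f$}

Let $R$ be a ring. A \emph{system of degree $D_0$} over $R$ is a tuple $f=(f_1,\dots,f_d)$ of elements of $R[x_1,\dots,x_d]$ such that $f_i-x_i^{D_0}$ has total degree less than $D_0$. The algebra $B_f=R[x]/(f)$ is then free of rank $D_0^d$ over $R$.

Let $y_{g,i}$ be the coordinate $u_i/u_0$ on the factor of $A$ indexed by $g\in P$. Define
$$\Phi_{f,i}=f_i\Big(\prod_{g\in P}y_{g,1}^m,\ \dots,\ \prod_{g\in P}y_{g,d}^m\Big)+\sum_{g\in P}y_{g,i}.$$
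This polynomial is $P$-invariant and has degree at most $D$ in the variables of each factor. After homogenization, we get an element $\Phi_f\in W^d\otimes R$. On the diagonal we have
\begin{equation}\label{eq:diag}
\delta\Phi_{f,i}=f_i(y^Q)+qy_i,\qquad\text{where } y^Q=(y_1^Q,\dots,y_d^Q).
\end{equation}
On the hyperplane $u_0=0$ of $\Delta$, the form $\delta\Phi_{f,i}$ restricts to $u_i^{qD}$. So there is no common zero on this hyperplane.

\begin{lemma}\label{lem:good}
Let $f$ be a system over a field $k$ of characteristic $p$. There exist a finite separable extension $k'/k$ and $\Psi\in W_0^d\otimes k'$ such that $\Phi_f+\Psi\in\U(k')$.
\end{lemma}

\begin{proof}
Since $p$ divides $m$, the differential of $\Phi_{f,i}$ is $\sum_g dy_{g,i}$ on the whole affine chart. So $\Phi_f$ is transverse at its zeros on $\Delta$. Apply Proposition \ref{prop:bertini}, and note that the points over a separable closure of $k$ are dense in an affine space.
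\end{proof}

\subsection{Equations for a finite \'etale cover}

Let now $R$ be $p$-henselian and $Y\to S=\spec R[1/p]$ finite \'etale.

\begin{lemma}\label{lem:system}
Let $a\geq1$. There exists a system $f$ over $R$, of some degree $D_0$ in some number $d$ of variables, such that:
\begin{enumerate}
\item $f_i\equiv x_i^{D_0}\pmod{p^a}$ for all $i$;
\item the degree of $Y$ is everywhere less than $D_0^d$;
\item $Y$ is an open and closed subscheme of $\spec B_f[1/p]$, on which the Jacobian matrix $J$ of $f$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose generators $x_1,\dots,x_d$ of the $R[1/p]$-algebra $\O(Y)$. After multiplying them by a large power of $p$, each $x_i$ is a root of a monic polynomial $\chi_i$ whose other coefficients lie in $p^aR$.

Let $I\subset R[1/p][x]$ be the ideal of $Y$. Since $Y$ is \'etale, differentiation identifies $I/I^2$ with $\O(Y)^d$. So there exist $h_1,\dots,h_d\in I$ whose Jacobian matrix is invertible on $Y$. We may scale them so that they lie in $p^aR[x]$.

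Multiplying the $\chi_i$ by powers of the variable, we may assume that they all have the same degree $D_0/2$, with $D_0$ as large as we wish. Put $f_i=\chi_i(x_i)^2+h_i$. For $D_0$ large this is a system which satisfies (1) and (2). It vanishes on $Y$, and it has the same Jacobian matrix there as $(h_1,\dots,h_d)$. So $\spec B_f[1/p]$ is \'etale over $S$ near $Y$, and the closed immersion of $Y$ into it is also open.
\end{proof}

By (3), there exist $b\in R[x]$ and an integer $N\geq0$ such that $h=b\det J$ equals $p^N$ on $Y$ and $0$ on the rest of $\spec B_f[1/p]$. As $B_f$ has no $p$-torsion, we get
\begin{equation}\label{eq:h}
h(h-p^N)\in(f_1,\dots,f_d)\quad\text{in }R[x].
\end{equation}
Note that $f$ and $N$ are chosen before $s$.

\subsection{Comparison between the fixed scheme and $Y$}

\begin{prop}\label{prop:compare}
Assume $s\geq2N+1$. The $S$-scheme defined by the equations $f(y^Q)+qy=0$ has an open and closed subscheme $Y^\circ$ with an $S$-morphism $Y^\circ\to Y$ which is finite locally free of constant degree $Q^d$.
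\end{prop}

\begin{proof}
In order to compute the degree, we introduce a parameter. Let $R'$ be a $p$-henselian $R$-algebra and $t\in R'$. The algebra
$$C=R'[y]/(f(y^Q)+tqy)$$
is finite and free over $R'$. Put $x=y^Q\in C^d$, so that $f(x)\equiv0\pmod{p^{2N+1}}$.

By \eqref{eq:h}, the element $\varepsilon=h(x)/p^N$ of $C[1/p]$ satisfies $\varepsilon^2-\varepsilon\in pC$. Hence $C[\varepsilon]$ is finite over $R'$, and so it is $p$-henselian. Let $\varepsilon_0$ be its unique idempotent congruent to $\varepsilon$ modulo $p$, and put $C^\circ=\varepsilon_0C[\varepsilon]$. In this ring, $\varepsilon\equiv1\pmod p$. The scheme $Y_t^\circ=\spec C^\circ[1/p]$ is open and closed in $\spec C[1/p]$.

We claim that $f$ has a unique zero $x^*$ with coordinates in $C^\circ$ such that $x^*\equiv x\pmod{p^{N+1}}$. Let $J'$ be the product of $b(x)$ with the adjugate matrix of $J(x)$. Then $J(x)J'=J'J(x)=p^N\varepsilon$. Taylor's formula gives
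$$f(x+p^{N+1}J'w)=f(x)+p^{2N+1}\big(\varepsilon w+p\,\theta(w)\big),$$
where $\theta$ is a polynomial map with coefficients in $C^\circ$. Modulo $p$, the equation
$$\varepsilon w+p\,\theta(w)=-p^{-2N-1}f(x)$$
has a solution, and its Jacobian matrix is the identity. Since $C^\circ$ is $p$-henselian, the solution lifts. This proves existence. If two such zeros differ by $v$, then $(J(x)+p^{N+1}J'')v=0$ for some matrix $J''$ over $C^\circ$. Multiplying by $J'$ and dividing by $p^N$, we get $(\varepsilon+pJ'J'')v=0$, whence $v=0$. The claim is proved.

We have $h(x^*)\in p^N(1+pC^\circ)$, so $h(x^*)$ is invertible on $Y_t^\circ$. Therefore $x^*$ defines a morphism
$$\phi_t:Y_t^\circ\to Y\otimes_RR'.$$
It is finite locally free, because over $R'[1/p]$ its source is finite locally free and its target is finite \'etale. By the uniqueness of $\varepsilon_0$ and $x^*$, the construction commutes with change of $(R',t)$.

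When $t=0$, the point $x$ is already a zero of $f$, and $\varepsilon$ is the idempotent defining $Y$. So $\phi_0$ is a base change of the map $y\mapsto y^Q$, and it has degree $Q^d$.

We must show that $\phi_1$ also has degree $Q^d$ when $R'=R$. Let $Y_1$ be a non empty open and closed subset of $Y$ on which this degree is constant. The image of $B_f$ in $\O(Y_1)$ is a non zero $p$-henselian ring. It has a maximal ideal, which contains $p$, and a minimal prime inside that ideal, which does not. Hence it maps to a complete valuation ring $V$ of rank one and mixed characteristic. This gives a point $z\in Y_1(V[1/p])$.

Now apply the construction to $R'=V\langle t\rangle$. Since $R'[1/p]$ is a domain, the degree of $\phi_t$ is constant along the section defined by $z$. Its values at $t=1$ and at $t=0$ are therefore equal.
\end{proof}

\section{Construction of the lifts}

\subsection{Reduction to the case where $T$ is killed by $p$}

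The following argument is due to Caruso and Liu (\cite{CL}, \S5). We recall it because we need it for sheaves.

\begin{lemma}\label{lem:devissage}
Let $T$ be a torsion local system killed by $p^n$, with $n\geq2$. Assume that $X$ realizes $T/p^{n-1}T$. Then there exists a local system $T_1$ killed by $p$ with the following property: if $X_1$ realizes $T_1$, then $X\sqcup X_1$ realizes $T$.
\end{lemma}

\begin{proof}
Choose a surjection $\Lambda\to T/p^{n-1}T$, with $\Lambda$ of finite index in $\HH(X)$. Put
$$M=T\times_{T/p^{n-1}T}\Lambda\quad\text{and}\quad T_1=M/pM.$$
On stalks, $M$ is the direct sum of a free $\Z_p$-module and of $p^{n-1}T$, which is killed by $p$. Hence $pM\cap p^{n-1}T=0$.

Let $\Lambda_1\to T_1$ be a surjection, with $\Lambda_1$ of finite index in $\HH(X_1)$. The sheaf $\Lambda_2=M\times_{T_1}\Lambda_1$ surjects onto $M$, and so onto $T$. The map $\Lambda_2\to\Lambda\oplus\Lambda_1$ has kernel $pM\cap p^{n-1}T=0$, and its cokernel is finite.
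\end{proof}

If $T$ is killed by $p$, it becomes trivial on a finite \'etale surjective cover $Y$, and so embeds in a finite sum of copies of $\F_p^Y$. It is therefore enough to realize the sheaves $\F_p^Y$.

\subsection{Proof of Theorem \ref{intro:main}}\label{subsec:main}

Let $Y\to S$ be finite \'etale. Choose $f$ and $N$ as in \S3.2, take $s=2N+1$, and form the family of \S\ref{subsec:def}.

Let $f^0$ be the system $(x_1^{D_0},\dots,x_d^{D_0})$ over $\Z$. By Lemma \ref{lem:good}, there exist a finite field $k$ of characteristic $p$ and $\bar\Psi\in W_0^d\otimes k$ such that $\Phi_{f^0}+\bar\Psi\in\U(k)$. Choose a finite \'etale $\Z_{(p)}$-algebra $\O$ with $\O/p\O=k$, and lift $\bar\Psi$ to $\Psi\in W_0^d\otimes\O$. Put
$$R'=R\otimes_{\Z_{(p)}}\O\quad\text{and}\quad\Phi=\Phi_f+\Psi\in W^d\otimes R'.$$
We have $\Phi\equiv\Phi_{f^0}+\Psi\pmod{p^a}$. So the inverse image of $\U$ is an open subset of $\spec R'$ which contains $\spec R'/pR'$. As $p$ lies in the Jacobson radical of $R'$, it is all of $\spec R'$.

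Thus $X=\X_\Phi$ is smooth and projective over $R'$, hence over $R$. Modulo $p^a$, it is the base change to $R/p^aR$ of $\X_{\Phi_{f^0}+\Psi}\otimes\O/p^a\O$, regarded as a scheme over $\Z/p^a\Z$.

Since $\delta\Psi=0$, the fixed scheme $\Y_\Phi$ is defined by the equations \eqref{eq:diag}. Let $\nu:\spec R'[1/p]\to S$ be the projection, which is finite \'etale and surjective. By Proposition \ref{prop:compare} and Corollary \ref{co:criterion}, the sheaf $\nu^*\F_p^Y$ is a subquotient of $\Phi^*R^r\pi_*\F_p$. Applying the exact functor $\nu_*$, we find that $\nu_*\nu^*\F_p^Y$ is a subquotient of $\HH(X)/p$. The same then holds for its subsheaf $\F_p^Y$. Since $\HH(X)$ is torsion free by Proposition \ref{prop:smith}, $X$ realizes $\F_p^Y$. Together with \S4.1, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{intro:bound}}

Here we replace Newton's method by the tubes of Abbes and Saito, which removes the loss of a factor $2$ in the exponent. Put $Y=\spec L$, write $\O_L=\O_K[x_1,\dots,x_d]/I$, and let $q=p^s$ with $s$ as in the statement. Consider the affinoid subdomain
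$$\mathcal T=\{x\ /\ |h(x)|\leq|q|\ \text{ for all }h\in I\}$$
of the closed unit polydisc. By \cite{AS}, \S3, the natural map $Y(\bar K)\to\pi_0(\mathcal T_{\bar K})$ identifies the target with $Y(\bar K)/G_K^{(es)}$. Under our assumption, it is a bijection.

As $\O_L$ is a regular local ring, $I/I^2$ is free of rank $d$. Let $h_1,\dots,h_d\in I$ lift a basis. Choose monic polynomials $\chi_i$ over $\O_K$, of the same large degree $D_0/2$, with $\chi_i(x_i)\in I$. Then $f_i=\chi_i(x_i)^2+h_i$ defines a system with $D_0^d>[L:K]$. It generates $I$ near $\spec\O_L$, so $\O_L$ is a direct factor of $B_f$.

Put $C=\O_K\langle t\rangle[y]/(f(y^Q)+tqy)$. The substitution $x=y^Q$ defines a homomorphism $B_f\to C/qC$. The idempotent of the factor $\O_L$ lifts to $C$ and cuts out a factor $C^\circ$, on which $h(y^Q)\in qC^\circ$ for all $h\in I$. The affinoid attached to $C^\circ[1/p]$ is finite and flat over the unit disc with coordinate $t$, and it maps to $\mathcal T$ by $y\mapsto y^Q$.

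The inverse image of a geometric connected component of $\mathcal T$ is open and closed, so it has constant degree over the disc. At $t=0$ this degree is $Q^d$, because the component contains exactly one point of $Y(\bar K)$. Let $Y^\circ$ be the fibre at $t=1$. We have obtained a $G_K$-equivariant map
$$Y^\circ(\bar K)\to\pi_0(\mathcal T_{\bar K})=Y(\bar K)$$
whose fibres have $Q^d$ points, counted with multiplicity.

By Lemma \ref{lem:good}, there exist a finite unramified extension $K'/K$ and $\Psi\in W_0^d\otimes\O_{K'}$ such that $\Phi=\Phi_f+\Psi$ lies in $\U(\O_{K'})$. Then $Y^\circ_{K'}$ is open and closed in the generic fibre of $\Y_\Phi$. In particular it is \'etale, and the map above is a morphism of degree $Q^d$. We conclude by Corollary \ref{co:criterion}, regarding $\X_\Phi$ as an $\O_K$-scheme as in \S\ref{subsec:main}. Its relative dimension is $r=d(p^s-1)$. \qed

\section{A result and some questions over global bases}
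\setcounter{theorem}{0}
\renewcommand\thetheorem{\thesection.\arabic{theorem}}

To pass from $p$-adic rings to number fields, we use the following result of Moret-Bailly (\cite{MB}, Th\'eor\`eme 1.3).

\begin{prop}[Moret-Bailly]\label{prop:MB}
Let $F$ be a number field, $\Sigma$ a finite set of finite places, and $B$ the complement of $\Sigma$ in $\spec\O_F$. Let $\V\to B$ be smooth, separated, surjective and of finite type, with geometrically irreducible generic fibre. For each $v\in\Sigma$, let $K_v/F_v$ be a finite Galois extension and $\Omega_v$ a non empty open subset of $\V(K_v)$, stable under $\gal(K_v/F_v)$.

Then there exist a finite extension $F'/F$ and a point of $\V$ over the normalization of $B$ in $F'$ such that, for all $v\in\Sigma$, the algebra $F'\otimes_FK_v$ is a product of copies of $K_v$ and the resulting points of $\V(K_v)$ lie in $\Omega_v$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{intro:global}]
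We may assume that $\Sigma$ contains the places above $p$. Suppose first that $T$ is killed by $p$, and let $L$ be its splitting field. Then $Y=\spec\O_L[1/p]$ is finite \'etale over $\O_F[1/p]$, and it is enough to realize $\F_p^Y$. Carry out the construction of \S\ref{subsec:main} for the ring $\O_F\otimes\Z_p$ and the pull-back of $Y$. This fixes $d$, $s$ and $D_0$.

Let $\V$ be the finite \'etale cover of $\U\otimes\O_F[1/p]$ which classifies the pairs $(Y^\circ,\phi)$, where $Y^\circ$ is open and closed in $\Y$ and $\phi:Y^\circ\to Y$ has constant degree $Q^d$. On a geometric fibre such pairs exist, since $[L:F]<D_0^d$, and the symmetric group permutes them transitively. So the generic fibre of $\V$ is geometrically irreducible by Lemma \ref{lem:fixed}.(2). Moreover $\V$ is smooth over $\O_F[1/p]$, and it is surjective by Corollary \ref{co:nonempty}.

For $v\in\Sigma$ and a finite unramified extension $K_v/F_v$, let $\Omega_v\subset\V(K_v)$ be the inverse image of $\U(\O_{K_v})$. It is open and Galois stable. It is not empty if $K_v$ is large enough: this follows from \S\ref{subsec:main} when $v$ divides $p$, and from smoothness and surjectivity otherwise.

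By the Lang--Weil estimates and Hensel's lemma, $\V(\O_{F_v})$ is not empty for almost all $v$. By Chebotarev's theorem, we can add to $\Sigma$ finitely many such places, unramified in $E$, whose Frobenius classes cover $\gal(E/F)$. For these places we take $K_v=F_v$ and $\Omega_v=\V(\O_{F_v})$.

Apply Proposition \ref{prop:MB}. The field $F'$ is unramified above $\Sigma$. The added places split completely in $F'$, so $F'\cap E=F$. The point $\Phi\in\U(F')$ that we obtain is integral at every finite place, and hence belongs to $\U(\O_{F'})$. By Corollary \ref{co:criterion}, the smooth projective $\O_{F'}$-scheme $\X_\Phi$ realizes $\F_p^Y$.

For general $T$, we use induction and Lemma \ref{lem:devissage}, enlarging the field at each step. The representation $T_1$ of that lemma is a subquotient of $T\oplus\HH(X)$. So it is again unramified outside $p$, and the first case applies to it over $F'$, with $EF'$ in place of $E$ and the places above $\Sigma$ in place of $\Sigma$.
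\end{proof}

This proof gives no control on the discriminant of $F'$. The theorems of Fontaine and Abrashkin, by contrast, depend on the base field having small discriminant. The following question is therefore the main one that we leave open.

\begin{question}
Is every finite $\Z_p[G_\Q]$-module which is unramified outside $p$ a subquotient of the cohomology of a smooth projective scheme over $\Z$?
\end{question}

There is a similar difficulty in the geometric direction. The families of Theorem \ref{intro:main} are constant modulo $p$, and they are built from functions on the base. So the method says nothing about a proper base.

\begin{question}
Let $\mathcal S$ be a smooth proper $\O_K$-scheme. Is every torsion local system on $\mathcal S_K$ a quotient of two lattices in a crystalline local system?
\end{question}

By Corollary \ref{intro:cris}, the answer is yes over the generic fibre of each affine open subset of the $p$-adic completion of $\mathcal S$.

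\end{document}
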